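\documentclass{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Steps and facets of the Ising crystal]{Step free energies and the facets of the Ising Wulff crystal at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ising model, Wulff crystal, facets, step free energy, roughening}

\begin{abstract}
We study the coordinate facets of the Wulff crystal of the nearest neighbor Ising model in dimension $d\geq3$, at any positive temperature below the critical one. We show that the free energy $\tau_k$ of a step of height $k$ exists at every orientation, and that $\tau_{k+1}-\tau_k$ equals the cusp of the surface tension for every $k\geq1$. The facet is therefore the Wulff shape of the free energy of one additional step. We deduce that there is no facet at any temperature where the Dobrushin state is translation invariant. When the Dobrushin state is extremal we show that the cusp also equals $\tau_1$. Such an identity was previously known only at low temperature.
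\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the nearest neighbor Ising model on $\Z^{d-1}\times(\Z+\frac12)$, $d\geq3$, at inverse temperature $\beta_c<\beta<\infty$. We write sites as $(x,z)$ and call $z$ the height. A function $g:\Z^{d-1}\to\Z$ determines an interface boundary condition
\[ \eta^g(x,z)=\sign(z-g(x)).\]
For a finite $B\subset\Z^{d-1}$ and a large integer $M$, the partition function in the box $\Lambda=\{(x,z):x\in B,\ |z|<M\}$ is
\[ Z_{B,M}(g)=\sum_{\sigma=\eta^g\text{ off }\Lambda}\exp\Big(\beta\sum_{uv}(\sigma_u\sigma_v-1)\Big),\]
where $uv$ runs over the edges meeting $\Lambda$. The cost of $g$ relative to a horizontal interface is
\begin{equation}\label{e.S}
S_B(g)=\lim_{M\to\infty}\log\frac{Z_{B,M}(0)}{Z_{B,M}(g)}.
\end{equation}
We absorb the factor $\beta$ into all free energies. The purpose of this paper is to compare two kinds of boundary data in \eqref{e.S}, slightly tilted planes and steps.

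Planes give the surface tension $\tau$, a convex, one-homogeneous function on $\R^d$. The cost per unit horizontal area of the slope $q\in\R^{d-1}$ is $f(q)=\tau(-q,1)-\tau(0,1)$, and the \emph{cusp} of the surface tension is
\[ \kappa(m)=\lim_{\theta\downarrow0}\frac{f(\theta m)}{\theta},\qquad m\in\R^{d-1}.\]
The Wulff crystal is the convex body with support function $\tau$. Its face with normal $e_d$ is a translate of
\begin{equation}\label{e.facet}
\mathcal F=\{y\in\R^{d-1}:\ y\cdot m\leq\kappa(m)\ \text{ for all } m\}.
\end{equation}
By the lattice symmetries there are two possibilities. Either $\kappa$ is a norm and $\mathcal F$ is a facet, or $\kappa\equiv0$, $\mathcal F$ is a point, and $\tau$ is differentiable at $e_d$.

To describe steps we may assume, by symmetry and homogeneity, that
\[ m=(1,m_2,\dots,m_{d-1}),\qquad |m_i|\leq1.\]
For integers $a,b$ let $[a,b]$ be the function equal to $a$ on $\{x\cdot m\leq0\}$ and to $b$ on $\{x\cdot m>0\}$. Put $N=(2L+1)^{d-2}$ and
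\[ B(L,n,r)=\{x\in\Z^{d-1}:\ -n<x\cdot m\leq r,\ \ |x_i|\leq L\ \text{ for } 2\leq i\leq d-1\}.\]
The \emph{free energy of a step of height $k\geq0$} is
\begin{equation}\label{e.step}
\tau_k(m)=\lim_{L,n,r\to\infty}\frac1N S_{B(L,n,r)}([0,k]),
\end{equation}
extended to all $m$ by symmetry and one-homogeneity. The classical step free energy is $\tau_1$.

Finally, a \emph{Dobrushin state} is a weak limit of the Gibbs measures with boundary condition $\eta^0$, along a sequence of boxes $\Lambda$ exhausting the lattice. The interface is called rough when this state is translation invariant.

Bricmont, El Mellouki and Fr\"ohlich \cite{BEF} proved that the step free energy is a lower bound for $\kappa$. Miracle-Sol\'e \cite{MS95} proved $\tau_1=\kappa$ in $d=3$ at low temperature. The expected picture, stated at the end of \cite{MS13}, is that this identity holds up to the roughening temperature, and that both sides vanish when the interface is rough. Both statements need an upper bound on $\kappa$ outside the range of cluster expansions. Our first result computes $\kappa$ from steps at every temperature.

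\begin{theorem}\label{t.main}
Let $d\geq3$ and $\beta>\beta_c$.
\begin{enumerate}[label=(\roman*)]
\item\label{part.exist} The limit \eqref{e.step} exists for every $m$ and $k$.
\item\label{part.cusp} For every $m$ we have $0\leq\tau_1(m)\leq\kappa(m)$ and
\[ \tau_{k+1}(m)-\tau_k(m)=\kappa(m)\ \text{ for all }\ k\geq1.\]
\end{enumerate}
In particular $\mathcal F$ is the Wulff shape of $\tau_2-\tau_1$, and it is a facet if and only if $\tau_2(e_1)>0$.
\end{theorem}

With this formula we can prove the conjectured disappearance of the facet in the rough phase.

\begin{theorem}\label{t.rough}
Let $d\geq3$ and $\beta>\beta_c$. If some Dobrushin state is translation invariant, then $\kappa\equiv0$ and $\tau_k\equiv0$ for all $k$. Thus, whenever the Wulff crystal has a facet with normal $e_d$, every Dobrushin state breaks translation invariance.
\end{theorem}

The first step is special because it interacts with both sides of the box. We identify its cost under a qualitative mixing hypothesis.

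\begin{theorem}\label{t.one}
Let $d\geq3$ and $\beta>\beta_c$. Suppose that some Dobrushin state is extremal or, more generally, satisfies
\begin{equation}\label{e.cluster}
\lim_{|y|\to\infty}\Cov(\sigma_{(0,z)},\sigma_{(y,z')})=0\ \text{ for all }\ z,z'.
\end{equation}
Then $\tau_k=k\kappa$ for every $k$. In particular $\tau_1=\kappa$.
\end{theorem}

We should be clear about what is not proved. Theorems \ref{t.rough} and \ref{t.one} give $\tau_1=\kappa$ except when the Dobrushin state is neither translation invariant nor satisfies \eqref{e.cluster}. A symmetric mixture of two rigid interfaces at fractional heights would be such a state. We do not expect this in the Ising model, but we cannot exclude it, and interfaces at half-integer heights do occur in other monotone models \cite{Peled}. Theorem \ref{t.main} holds in that case too. We also do not prove the converse of Theorem \ref{t.rough}, or the existence of a rough phase.

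The main difficulty is to attach one more step to a long staircase at no extra cost. Freezing the spins on a vertical wall between the two pieces changes the free energy by at least a constant times $N$, which is the order of the quantity being computed. We cut and paste along the wall instead, and the error is then bounded by the difference of the mean heights of two ordered states on the wall. To make this difference small we place a weak quadratic potential for the height on the wall. A reflection inequality shows that the cost of a step is monotone in the strength of this potential. In a wide strip the costs at zero and at infinite strength almost agree, so the derivative in the strength is small. The key point, Proposition \ref{p.heights}, converts this into closeness of mean heights.

\subsection{Literature and motivation}
The Wulff construction for the Ising model in $d\geq3$ is due to Bodineau \cite{Bod99} and to Cerf and Pisztora \cite{CP}. It reduces the shape of a large droplet to the function $\tau$, whose existence and convexity were proved by Messager, Miracle-Sol\'e and Ruiz \cite{MMR}. Whether the droplet has facets is then a question about $\kappa$. The surveys \cite{IV,MS13} describe the conjectured link between this question and roughening.

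Dobrushin \cite{Dob} proved that the horizontal interface is rigid at low temperature, and van Beijeren \cite{vB} extended this up to the critical temperature of dimension $d-1$. Inequalities bearing on the nature of the roughening transition were obtained by Bricmont, Fontaine and Lebowitz \cite{BFL} and in \cite{BEF}. A lower bound on $\kappa$, as in \cite{BEF}, can produce a facet but cannot rule one out. The matching upper bound of \cite{MS95} comes from a cluster expansion for steps. Recently Jiang and Lang \cite{JL} showed that Dobrushin states are never translation invariant when $d\geq4$ and $\beta>\beta_c$, so the case of interest in Theorem \ref{t.rough} is $d=3$.

Several of our tools are borrowed. The reflection inequalities are those of Messager and Miracle-Sol\'e \cite{MM}, and we prove them with the variables of Ellis and Monroe \cite{EM}. The principle that equality in one correlation inequality forces equality in others is due to Lebowitz \cite{Leb}; we need a quantitative form of it. Lemma \ref{l.response} is a version of Griffiths' bound \cite{Gri} of long range order by spontaneous magnetization. Cutting and pasting ordered plane-like solutions where they nearly agree is a technique from the deterministic theory of periodic media, see Chambolle, Goldman and Novaga \cite{CGN} and Feldman \cite{Fel}. Lemma \ref{l.glue} is a counterpart at positive temperature.

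\section{Background}
This section fixes conventions and collects standard facts. We refer to \cite{FV} for the FKG and Griffiths inequalities.

\subsection{Notation}
Constants $C$ depend only on $d$ and $\beta$, and further dependence is shown by subscripts. The outer vertex boundary of $B$ is $\partial B$. An integer $j$ also denotes the constant function $g\equiv j$. The pure phases are $\mu^+$ and $\mu^-$, and $m^*$ is the spontaneous magnetization.

We will add terms $\sum_u\phi_u\sigma_u$ to the exponent in $Z_{B,M}$, and call $\phi$ the external field. The \emph{total field} is the external field plus the field exerted by the boundary condition. The minus phase lies below the interface, so we call one measure \emph{higher} than another if its total field is pointwise smaller. Any finite family of measures in $\Lambda$ can be coupled so that a higher measure always has pointwise smaller spins. This follows from FKG by sampling the spins one at a time with common uniform variables. We call it the monotone coupling. The height of the column above $x$ is
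\[ h_x=-\frac12\sum_z\big(\sigma_{(x,z)}-\sign z\big).\]
For two ordered measures, the difference of the means of $h_x$ is the expected number of disagreements in that column.

\subsection{Cylinders}
For fixed $B$ the layers of $\Lambda$ form a one-dimensional Markov field with bounded interactions. Hence the Gibbs measures converge as $M\to\infty$. Moreover the effect on $\la\sigma_{(x,z)}\ra$ of replacing $g$ by $g'$ decays exponentially in $|z|$, uniformly in $M$ and in the external field. The corresponding ratio of partition functions is the expectation of a local function, so it converges too.

We always send $M\to\infty$ first. Differentiations and couplings are performed at finite $M$, and we pass to the limit in the resulting inequalities. The sums over $z$ which occur converge uniformly in $M$, either by the decay just mentioned or by \eqref{e.tail} below.

We will use three properties of $S_B$:
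\begin{gather}
S_B(g+1)=S_B(g)=S_B(-g),\label{e.sym}\\
|S_B(g)-S_B(g')|\leq C\sum_{y\in\partial B}|g(y)-g'(y)|,\label{e.lip}\\
S_B(g\vee g')+S_B(g\wedge g')\leq S_B(g)+S_B(g').\label{e.sub}
\end{gather}
For the first identity, note that $Z_{B,M}(g)$ and $Z_{B,M}(g+1)$ are obtained from the box $-M-1<z<M$ with data $g$ by freezing its bottom layer or its top layer. The probabilities of these two events have the same positive limit, by spin flip symmetry. The second identity comes from reflection combined with spin flip. The bound \eqref{e.lip} is immediate, and \eqref{e.sub} holds because, by FKG, $\log Z$ is supermodular in the total field. Applying \eqref{e.sub} to $[a,b]$ and $[b,a]$ gives $S_B([a,b])\geq0$.

\subsection{Surface tension}
\begin{lemma}[\cite{MMR}]\label{l.tension}
Let $g(x)=\lceil q\cdot x\rceil$, and let $B$ be the set of lattice points in a parallelepiped with fixed edge directions. Then $S_B(g)/|B|\to f(q)$ as all side lengths tend to infinity. The function $f$ is convex and even, and $f(0)=0$.
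\end{lemma}

This is usually stated for coordinate boxes, so we recall why the shape does not matter. Let $F_B(g)=\lim_M\log(Z^+_{B,M}/Z_{B,M}(g))$, where $Z^+$ has plus boundary condition. Then $S_B(g)=F_B(g)-F_B(0)$. Griffiths' inequality $|\la\sigma_A\ra^{\eta}|\leq\la\sigma_A\ra^+$ gives $0\leq F_B(g)\leq F_{B'}(g)+C_q|B\setminus B'|$ for $B'\subset B$. Also $F$ is additive over non-adjacent sets and satisfies \eqref{e.lip}. Packing cubes into $B$, and translates of $B$ into a much larger cube, gives the same limit as for cubes.

By convexity, $f(\theta m)\geq\theta\kappa(m)$ for all $\theta\geq0$.

\section{Reflection inequalities}\label{s.reflection}
In this section we compare two measures in the same box using the reflection $R(x,z)=(x,-z)$. For $u$ in the upper half $\Lambda^+$ of $\Lambda$ define
\[ s_u=-\tfrac12(\sigma_u+\sigma_{Ru}),\qquad t_u=\tfrac12(\sigma_u-\sigma_{Ru}).\]
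Then $h_x=\sum_{z>0}s_{(x,z)}$. A total field $\phi$ contributes $\sum_{u\in\Lambda^+}(\alpha_us_u+\lambda_ut_u)$ to the exponent, where
\[ \alpha_u=-(\phi_u+\phi_{Ru}),\qquad\lambda_u=\phi_u-\phi_{Ru}.\]
Part (i) of the next lemma is the inequality of \cite{MM}. We include its proof because part (ii) uses the same expansion.

\begin{lemma}\label{l.reflection}
Let $\la\cdot\ra$ and $\la\cdot\ra'$ be Ising measures in $\Lambda$ whose total fields satisfy
\begin{equation}\label{e.order}
\alpha\geq\alpha'\geq0,\qquad\lambda'\geq\lambda\geq0.
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item If $P$ is a monomial in the variables $s_u$, then $\la P\ra\geq\la P\ra'\geq0$. If $P$ is a monomial in the variables $t_u$, then $\la P\ra'\geq\la P\ra\geq0$.
\item Suppose that $u,v\in\Lambda^+$ are joined by a path in $\Lambda^+$ with at most $A$ sites, that $\alpha,\lambda'\leq A$ on this path, and that $\lambda'_u,\lambda'_v\geq1/A$. Then
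\[ \la s_us_v\ra-\la s_us_v\ra'\leq C_A\big(\la t_u\ra'-\la t_u\ra+\la t_v\ra'-\la t_v\ra\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
1. Let $\mathbb E$ be the product of the two measures. At each site of $\Lambda^+$ set
\[ \xi=(\xi^1,\xi^2,\xi^3,\xi^4)=(s+s',\ s-s',\ t'+t,\ t'-t).\]
Let $\Gamma$ be the group of sign vectors in $\{\pm1\}^4$ with product $1$. The sixteen values of $\xi$ are the vectors $\pm2e_i$ and the elements of $\Gamma$. So we may write $\xi^i=\epsilon^i\zeta^i$ with
\[ \epsilon\in\Gamma,\qquad\zeta\in\{2e_1,2e_2,2e_3,2e_4,(1,1,1,1)\},\]
giving weight $\frac14$ to the first four values of $\zeta$ to correct for overcounting.

The edges between $u$ and $Ru$ contribute to the exponent of $\mathbb E$ a bounded function of $\zeta_u$, since $\sigma_u\sigma_{Ru}=s_u^2-t_u^2$. The rest of the exponent is
\[ \beta\sum_{uv\subset\Lambda^+}\sum_{i=1}^4\xi^i_u\xi^i_v+\sum_{u\in\Lambda^+}\sum_{i=1}^4J^i_u\xi^i_u,\qquad J=\tfrac12(\alpha+\alpha',\,\alpha-\alpha',\,\lambda'+\lambda,\,\lambda'-\lambda),\]
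and all coefficients are nonnegative. Expand each edge factor as
\[ e^{\beta\xi^i_u\xi^i_v}=\cosh(\beta\zeta^i_u\zeta^i_v)+\epsilon^i_u\epsilon^i_v\sinh(\beta\zeta^i_u\zeta^i_v),\]
and each site factor in the same way. Insert a monomial in $\xi$ and sum over the signs. The sum over $\epsilon_u\in\Gamma$ equals $8$ if the four exponents of $\epsilon^1_u,\dots,\epsilon^4_u$ have the same parity, and is zero otherwise. Thus the expectation of the monomial is a sum of nonnegative terms. A term is indexed by $\zeta$ and by a choice of $\cosh$ or $\sinh$ in every factor, subject to the parity condition at every site.

2. The differences $P(s)-P(s')$ and $P(t')-P(t)$ are polynomials in $\xi$ with nonnegative coefficients, and so are $P(s)$ and $P(t')$. Applying step 1 to the given pair of measures, and to two copies of either one, proves (i).

3. We have $2(s_us_v-s'_us'_v)=\xi^1_u\xi^2_v+\xi^2_u\xi^1_v$. By symmetry, (ii) follows from
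\begin{equation}\label{e.surgery}
\mathbb E[\xi^1_u\xi^2_v]\leq C_A\,\mathbb E[\xi^4_v].
\end{equation}
We may assume that the path is simple. Take a nonzero term on the left and modify it as follows. Set $\zeta=(1,1,1,1)$ at every site of the path. Exchange $\cosh$ and $\sinh$ in the factors with $i=1$ on the edges of the path, and in the site factor with $i=3$ at $v$. Replace the monomial by $\xi^4_v$. All four parities change at $v$ and none changes elsewhere, also when $u=v$. So we obtain a term on the right of \eqref{e.surgery}, and the map is at most $5^A$ to one.

Only $C_A$ factors and site weights are affected. A factor which was not exchanged decreases by at most a bounded ratio. Indeed its argument is bounded and is at least a quarter of the old one. An exchanged factor was at most $C_A$, and is now at least $\min\{1,\sinh\beta,\sinh(1/2A)\}$. This proves \eqref{e.surgery}.
\end{proof}

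We record how the lemma will be applied. A boundary column of height $g(y)\geq0$ contributes $(\alpha,\lambda)=(2\beta,0)$ at heights $0<z<g(y)$, and $(0,2\beta)$ above. Hence \eqref{e.order} holds when $\la\cdot\ra$ has data $g\geq0$ and $\la\cdot\ra'$ has data $0$.

Freezing the spins at $u$ and $Ru$ to their values in $\eta^0$ is the limit $\lambda_u\to\infty$. So, with data $0$ and no external field, $\la s_us_v\ra$ increases with the box. We call its limit $\la s_us_v\ra^\pm$. This is the value in every Dobrushin state, and it is invariant under horizontal translations. Since $s_u$ has mean zero in a Dobrushin state, \eqref{e.cluster} implies
\begin{equation}\label{e.sdecay}
\la s_{(x,z)}s_{(y,z')}\ra^\pm\to0\ \text{ as }\ |x-y|\to\infty,\ \text{ for all } z,z'>0.
\end{equation}

\section{Steps in a strip}\label{s.strip}
Here we prove that the step free energies exist and that their increments are at most $\kappa$. We then select the strips in which the opposite inequality will be proved. The direction $m$ is fixed and is dropped from the notation.

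\subsection{Existence of the limit}
\begin{lemma}\label{l.freeze}
If $g$ takes at most two values and $B'\subset B$, then
\[ S_B(g)\leq S_{B'}(g)+2\beta\sum|g(x)-g(y)|,\]
where the sum is over the edges $xy$ of $\Z^{d-1}$ which meet $B$ but not $B'$.
\end{lemma}
\begin{proof}
By induction we may take $B'=B\setminus\{x\}$. By \eqref{e.sym} we may assume $g(x)=0$ and $g\geq0$. Let $\pi(g)$ be the probability, with data $g$, that the column above $x$ agrees with $\eta^0$. The indicator of this event is the product of $(t_u+t_u^2)/2$ over the upper half of the column. Hence $\pi(g)\leq\pi(0)$ by Lemma \ref{l.reflection}. On the other hand
\[ \pi(g)Z_{B,M}(g)=Z_{B',M}(g)\exp\Big(-2\beta-2\beta\sum_{y\sim x,\ y\notin B}g(y)\Big).\]
Divide by the same identity for the data $0$ and send $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main} part \ref{part.exist}]
Fix $B_0=B(\ell,n_0,r_0)$ with $\ell,n_0,r_0\geq1$, and let $B=B(L,n,r)$ be much larger. Consider the translates $B_0+y$, where $y\in\Z^{d-1}$ satisfies
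\[ (y_2,\dots,y_{d-1})\in(2\ell+2)\Z^{d-2},\qquad-1<y\cdot m\leq0.\]
Let $B'$ be the union of those contained in $B$. They are pairwise non-adjacent, so $S_{B'}$ is the sum of their contributions. The function $[0,k]$ and its translate by $y$ differ at no more than $C\ell^{d-3}$ points of $\partial(B_0+y)$. By \eqref{e.lip} each contribution is at most $S_{B_0}([0,k])+Ck\ell^{d-3}$. At most $CN(1/\ell+\ell/L)$ edges across the step meet $B$ but not $B'$. Lemma \ref{l.freeze} now gives
\[ \limsup_{L,n,r\to\infty}\frac{S_B([0,k])}{N}\leq\frac{S_{B_0}([0,k])}{(2\ell+1)^{d-2}}+\frac{Ck}{\ell}.\]
Take the lower limit as $\ell,n_0,r_0\to\infty$.
\end{proof}

If $B(L,1,1)\subset B'\subset B\subset B(L,n,r)$ and $g=[0,k]$, then the sum in Lemma \ref{l.freeze} vanishes. It follows that coordinate boxes whose width is sent to infinity first, as in \cite{MS13}, give the same limit \eqref{e.step}.

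\subsection{Long strips}
By a diagonal argument, fix a sequence $L\to\infty$ along which
\[ \gamma(w,k)=\lim_L\frac1NS_{B(L,0,w)}([0,k])\]
exists for all integers $w\geq1$, $k\geq0$. Moving the step inside a strip of fixed width changes the data at only $O(L^{d-3})$ boundary points. Translating by $ne_1$ and using \eqref{e.sym} and \eqref{e.lip}, we get along the same sequence
\begin{equation}\label{e.gamma}
\frac1NS_{B(L,n,r)}([a,b])\to\gamma(n+r,|b-a|).
\end{equation}

\begin{lemma}\label{l.gamma}
The function $\gamma$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $0\leq\gamma(w,k)\leq Ck$, and $\gamma(w,k)$ decreases to $\tau_k$ as $w\to\infty$.
\item $\gamma(w,k)$ is convex in $k$.
\item If $w\to\infty$ and $k/w\to\theta$, then $\gamma(w,k)/w\to f(\theta m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{e.lip}, Lemma \ref{l.freeze}, \eqref{e.gamma} and the existence of \eqref{e.step}. For (ii) apply \eqref{e.sub} to $[0,k+1]$ and $[1,k]$, whose minimum and maximum are $[0,k]$ and $[1,k+1]$. For (iii) observe that $[0,k]$ and $\lceil\theta m\cdot x\rceil$ differ by $o(w)$ on the two large faces of the strip. The other faces are negligible if $L$ is large enough depending on $w$. Since $|B(L,0,w)|=wN$, the claim follows from \eqref{e.lip} and Lemma \ref{l.tension}.
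\end{proof}

The case $k=0$ of the next statement is the inequality of \cite{BEF}.

\begin{corollary}\label{c.upper}
The sequence $\tau_k$ is convex, and $\tau_{k+1}-\tau_k\leq\kappa$ for all $k\geq0$.
\end{corollary}
\begin{proof}
Convexity passes to the limit. For $\theta>0$, $k\geq1$ and large $w$ we have $\gamma(w,k)/k\leq\gamma(w,\lfloor\theta w\rfloor)/\lfloor\theta w\rfloor$. Sending $w\to\infty$ and then $\theta\to0$ gives $\tau_k\leq k\kappa$. A convex sequence with this bound has all increments at most $\kappa$.
\end{proof}

\begin{lemma}\label{l.choice}
There are integers $r_n\geq n$ and $k_n\geq2$ such that, with $w_n=n+r_n$,
\begin{gather}
\gamma(r_n,k)-\gamma(w_n,k)\leq C/n\ \text{ for }\ k\in\{k_n,k_n+1\},\label{e.smallloss}\\
\gamma(w_n,k_n+1)-\gamma(w_n,k_n)\geq\kappa-1/n.\label{e.slope}
\end{gather}
\end{lemma}
\begin{proof}
Fix $n$, and for large $k$ consider the values $r=n^2k+jn$ with $0\leq j<nk$. The nonnegative quantities
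\[ \gamma(r,k)-\gamma(r+n,k)+\gamma(r,k+1)-\gamma(r+n,k+1)\]
have sum at most $Ck$. So one of them is at most $C/n$. For this $r$, the width $w=r+n$ lies in $[n^2k,2n^2k]$. Lemma \ref{l.gamma}(iii) and $f(\theta m)\geq\theta\kappa$ show that $\gamma(w,k)/k\geq\kappa-1/n$ once $k$ is large. Convexity in $k$ gives \eqref{e.slope}.
\end{proof}

\section{A weak potential on a wall}\label{s.wall}
The goal of this section is Proposition \ref{p.heights}. It says that a weak potential is enough to keep distant steps away from a prescribed wall.

Let $B=B(L,n,r)$ with $n,r\geq2$, and let
\[ W=\{x\in B:\ -1<x\cdot m\leq0\}.\]
The set $W$ has one point for each value of $(x_2,\dots,x_{d-1})$, so $|W|=N$. Since $|m_i|\leq1$, no edge joins $\{x\cdot m\leq-1\}$ to $\{x\cdot m>0\}$. The \emph{wall} is the union of the columns above $W$.

\subsection{Response to a small field}
Given $\ell\leq L$, cut each line of $W$ in the $x_2$ direction into consecutive blocks $Q$ with $\ell\leq|Q|\leq2\ell$. Consecutive points of a block are joined by a path in $B$ with at most two edges. We write $\Av$ for the average over blocks with weights $|Q|/N$. For an integer $K\geq1$ set
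\[ Y_Q=\frac1{|Q|}\sum_{x\in Q}\ \sum_{0<z<K}s_{(x,z)}.\]

\begin{lemma}\label{l.response}
Let $\la\cdot\ra_0$ have data $0$ and external field $pz$ on the wall, where $p\geq0$. Let $\la\cdot\ra_\delta$ be its tilt by $\exp(\delta\sum_{x\in W}h_x)$. Then for $\delta>0$
\[ \Av\la Y_Q^2\ra_0^{1/2}\leq\Av\la Y_Q\ra_\delta+\Big(\frac K{\ell\delta}\Big)^{1/2}.\]
\end{lemma}
\begin{proof}
The tilt adds $\delta$ to $\alpha$ on the wall and does not change $\lambda$. By Lemma \ref{l.reflection}(i), for $0\leq\delta'\leq\delta$,
\[ \la Y_Q^2\ra_0\leq\la Y_Q^2\ra_{\delta'}\leq\la Y_Q\ra_\delta^2+\Var_{\delta'}(Y_Q).\]
The variables $s_u$ have nonnegative covariances by FKG, so
\[ \frac{d}{d\delta'}\Av\la Y_Q\ra_{\delta'}=\Av\Cov_{\delta'}\Big(Y_Q,\sum_{x\in W}h_x\Big)\geq\ell\,\Av\Var_{\delta'}(Y_Q).\]
Since $0\leq\la Y_Q\ra_{\delta'}\leq K$, some $\delta'$ has $\Av\Var_{\delta'}(Y_Q)\leq K/(\ell\delta)$. Take square roots in the first display and average.
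\end{proof}

\subsection{The quadratic potential}
Put the external field $p(z-\theta)$ on the wall. A column equal to $\sign(z-j)$ then pays $p(j-\theta)^2$, up to a constant. Write $\la\cdot\ra_{g,p,\theta}$ and $Z_{p,\theta}(g)$ for the measure and partition function with data $g$, and define
\[ H_{p,\theta}(g)=\frac1N\sum_{x\in W}\la h_x\ra_{g,p,\theta},\qquad\rho_{p,\theta}(g,g')=\frac1N\log\frac{Z_{p,\theta}(g)}{Z_{p,\theta}(g')},\]
both in the limit $M\to\infty$.

Fix $0<p_0\leq1$. For $p\in[p_0,2p_0]$, $|\theta|\leq3$ and $x\in W$, conditioning on the neighboring spins gives
\begin{equation}\label{e.tail}
\big\la\mathbf 1\{\sigma_{(x,z)}\neq\sign z\}\big\ra_{g,p,\theta}\leq Ce^{-2p_0|z|}.
\end{equation}
In particular $|H_{p,\theta}(g)|\leq C_{p_0}$, whatever $g$ and $B$ are. By FKG, $H_{p,\theta}(g)$ is nondecreasing in $g$ and in $\theta$. Vertical translation and reflection give
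\begin{equation}\label{e.Hsym}
H_{p,\theta+1}(g+1)=H_{p,\theta}(g)+1,\qquad H_{p,-\theta}(-g)=-H_{p,\theta}(g),
\end{equation}
so that $H_{p,j}(j)=j$. The same two transformations preserve $\rho$. Finally
\begin{equation}\label{e.dtheta}
\partial_\theta\rho_{p,\theta}(g,g')=2p\big(H_{p,\theta}(g)-H_{p,\theta}(g')\big).
\end{equation}

If $g\geq0$, then Lemma \ref{l.reflection}(i) gives
\[ \partial_p\rho_{p,0}(g,0)=\frac1N\sum_{x\in W}\sum_{z>0}2z\big(\la t_{(x,z)}\ra_{g,p,0}-\la t_{(x,z)}\ra_{0,p,0}\big)\leq0.\]
By symmetry, $\rho_{p,j}(g,j)$ is nonincreasing in $p\in[0,\infty]$ whenever $g\geq j$ or $g\leq j$. Here $p=\infty$ means that the wall is frozen to $\eta^j$. At $p=0$ the value is $-S_B(g)/N$.

For the rest of this section and the next, $B=B(L_n,n,r_n)$, with $r_n,k_n,w_n$ from Lemma \ref{l.choice}. The notation $o(1)$ refers to $n\to\infty$.

\begin{definition}
A sequence $g=g_n$ is \emph{detached at height $j$} if either $g_n\geq j$ for all $n$ or $g_n\leq j$ for all $n$, and
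\[ \rho_{0,j}(g,j)-\rho_{\infty,j}(g,j)=o(1).\]
\end{definition}

\begin{lemma}\label{l.detached}
We can choose $L_n\geq n$ so that the following holds for $a\in\{-1,0\}$ and $b\in\{0,1,k_n\}$. The sequence $[a,b]$ is detached at height $a$, and also at height $b$ if $b\in\{0,1\}$. Moreover, uniformly in $p\geq0$,
\begin{equation}\label{e.anyp}
\rho_{p,a}([a,b],a)=-\gamma(w_n,b-a)+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Freezing the wall splits $B$ into strips of widths $n-1$ and $r_n$. If the wall is frozen at height $a$, the first strip cancels from the ratio. If it is frozen at height $b$, the second one does. In both cases the remaining discrepancies involve $O(L^{d-3})$ columns. So for fixed $n$, as $L\to\infty$ along our sequence,
\[ \rho_{\infty,a}([a,b],a)\to-\gamma(r_n,b-a),\qquad\rho_{\infty,b}([a,b],b)\to-\gamma(n-1,b-a).\]
At $p=0$ both ratios tend to $-\gamma(w_n,b-a)$. Choose $L_n$ so that these finitely many limits are attained within $1/n$. Detachment follows from \eqref{e.smallloss} if $b=k_n$, and from Lemma \ref{l.gamma}(i) otherwise. Monotonicity in $p$ gives \eqref{e.anyp}.
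\end{proof}

\subsection{Mean heights on the wall}
\begin{proposition}\label{p.heights}
Let $g=g_n\geq0$ be detached at height $0$, and fix $0<p_0\leq1$. Every subsequence has a further subsequence along which
\begin{equation}\label{e.close}
\lim_{\theta\downarrow0}\lim_{n\to\infty}\frac1{p_0}\int_{p_0}^{2p_0}\big(H_{p,\theta}(g)-H_{p,\theta}(0)\big)\,dp=0.
\end{equation}
If \eqref{e.cluster} holds, the same is true with the integrand $H_{p,\theta}(g)$.
\end{proposition}
\begin{proof}
The averages in $p$ of $H_{p,\theta}(g)$ and $H_{p,\theta}(0)$ are nondecreasing in $\theta\in[0,1]$ and uniformly bounded. By Helly's theorem they converge pointwise along a subsequence, to functions $P\geq P^0\geq0$. We must show $P(0+)\leq P^0(0+)$.

1. (The variables $t$) For $0\leq\theta\leq1$ the measures $\la\cdot\ra_{g,p,\theta}$ and $\la\cdot\ra_{0,p,0}$ satisfy \eqref{e.order}. Hence every term of
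\[ T(p,\theta)=\frac1N\sum_{x\in W}\sum_{z>0}2z\big(\la t_{(x,z)}\ra_{0,p,0}-\la t_{(x,z)}\ra_{g,p,\theta}\big)\]
is nonnegative. At finite $M$ let $G(p,\theta)=N^{-1}\log(Z_{p,\theta}(g)/Z_{p,0}(0))$. Then
\[ \partial_pG=-T+2\theta H_{p,\theta}(g),\qquad\partial_\theta G=2pH_{p,\theta}(g).\]
Integrate these identities, use $|H|\leq C_{p_0}$, and send $M\to\infty$. Since $g$ is detached,
\begin{equation}\label{e.T}
\int_{p_0}^{2p_0}T(p,\theta)\,dp\leq\rho_{p_0,0}(g,0)-\rho_{2p_0,0}(g,0)+C_{p_0}\theta\leq o(1)+C_{p_0}\theta.
\end{equation}

2. (The variables $s$) Fix $K$ and $\ell$. Any two sites appearing in $Y_Q$ are joined by a path in $\Lambda^+$ with at most $4\ell+K$ sites, all of height less than $K$. On this path $\alpha,\lambda'\leq C_K$, and at its endpoints $\lambda'\geq p_0$. Lemma \ref{l.reflection}(ii) gives
\[ \la Y_Q^2\ra_{g,p,\theta}\leq\la Y_Q^2\ra_{0,p,0}+C_{K,\ell,p_0}\sum_{x\in Q}\ \sum_{0<z<K}\big(\la t_{(x,z)}\ra_{0,p,0}-\la t_{(x,z)}\ra_{g,p,\theta}\big).\]
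Take square roots and average over blocks. The part of $h_x$ with $z>K$ is controlled by \eqref{e.tail}, and we find
\[ H_{p,\theta}(g)\leq\Av\la Y_Q^2\ra_{0,p,0}^{1/2}+C_{K,\ell,p_0}T(p,\theta)^{1/2}+C_{p_0}e^{-2p_0K}.\]
Now average in $p$, send $n\to\infty$, and then $\theta\to0$. By \eqref{e.T} the middle term disappears:
\begin{equation}\label{e.P}
P(0+)\leq\limsup_{n\to\infty}\frac1{p_0}\int_{p_0}^{2p_0}\Av\la Y_Q^2\ra_{0,p,0}^{1/2}\,dp+C_{p_0}e^{-2p_0K}.
\end{equation}

3. (Conclusion) Let $0<\theta_1\leq1$ and apply Lemma \ref{l.response} with $\delta=2p\theta_1$. The tilted measure is $\la\cdot\ra_{0,p,\theta_1}$. In it every $s_u$ has nonnegative mean, so $\Av\la Y_Q\ra_{0,p,\theta_1}\leq H_{p,\theta_1}(0)$. Therefore
\[ P(0+)\leq P^0(\theta_1)+\Big(\frac K{2p_0\theta_1\ell}\Big)^{1/2}+C_{p_0}e^{-2p_0K}.\]
Send $\ell\to\infty$, then $K\to\infty$, and then $\theta_1\to0$. This proves \eqref{e.close}.

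Finally, $\la Y_Q^2\ra_{0,p,0}\leq\la Y_Q^2\ra^\pm$ by Lemma \ref{l.reflection}(i). If \eqref{e.cluster} holds, then by \eqref{e.sdecay} the right side tends to zero as $\ell\to\infty$, uniformly in $Q$. In that case \eqref{e.P} gives $P(0+)=0$.
\end{proof}

\section{Adding one step}\label{s.adding}
We can now prove the upper bounds on $\kappa$. The idea is to compare the cost of raising the right boundary for two different heights of the left boundary. The next lemma expresses this cost through a single function on the wall.

\subsection{Cutting and pasting}
Let $W'$ be the set of $x\in\partial B$ with $-1<x\cdot m\leq0$. Then $|W'|\leq CN/L$.

\begin{lemma}\label{l.glue}
Let $B=B(L,n,r)$, let $b'<b$, and let $M$ be large and finite. There is a function $X$ of the spins above $W\cup W'$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For any two configurations $\omega,\omega'$ of these spins,
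\[ X(\omega')-X(\omega)\leq C\,\#\{u:\ \omega'_u=-1,\ \omega_u=1\}.\]
The constant does not depend on $b$ or $b'$.
\item For every $a$ and every external field supported on the wall,
\[ \la X\ra_{[a,b']}\leq\log\frac{Z([a,b])}{Z([a,b'])}\leq\la X\ra_{[a,b]}.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the edges meeting $\Lambda$ which have an endpoint in $\{x\cdot m>0\}$. Let $\mathcal R_b(\omega)$ be their Boltzmann weight, with right boundary height $b$, summed over the spins of $\Lambda\cap\{x\cdot m>0\}$. It depends on the remaining spins only through the configuration $\omega$ above $W\cup W'$. Set $X=\log(\mathcal R_b/\mathcal R_{b'})$.

The rest of the Boltzmann weight does not depend on $b$. So
\[ \frac{Z([a,b])}{Z([a,b'])}=\la e^X\ra_{[a,b']}=\frac1{\la e^{-X}\ra_{[a,b]}},\]
and (ii) is Jensen's inequality.

Flipping one spin of $\omega$ changes $X$ by at most $8d\beta$. Also $e^{X(\omega)}$ is the expectation, given $\omega$ and with right boundary height $b'$, of $\exp(-2\beta\sum\sigma_u)$. The sum is over the edges from $u\in\Lambda$ to the boundary spins which change sign when $b'$ is raised to $b$. This is a decreasing function of the spins, so $X$ is decreasing in $\omega$ by FKG. Thus $X(\omega')\leq X(\omega\wedge\omega')$, and (i) follows.
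\end{proof}

For the quadratic potential write $X_{p,\theta}(g)=N^{-1}\la X\ra_{g,p,\theta}$. Suppose $g\leq g'$, $\theta\leq\theta'$, and $g'-g\leq2$ on $W'$. Then (i) and the monotone coupling give
\begin{equation}\label{e.Xclose}
0\leq X_{p,\theta'}(g')-X_{p,\theta}(g)\leq C\big(H_{p,\theta'}(g')-H_{p,\theta}(g)\big)+C/L.
\end{equation}
Below, $X$ is eliminated from each chain of inequalities before $M\to\infty$.

\subsection{The cost of an additional step}
\begin{proof}[Proof of Theorem \ref{t.main} part \ref{part.cusp}]
By Corollary \ref{c.upper} it suffices to prove $\kappa\leq\tau_2-\tau_1$. Fix $p_0,\ep\in(0,1)$, and write $k=k_n$, $w=w_n$.

1. (Choice of the potential) By Lemma \ref{l.detached} and symmetry, the sequences $[0,k]$, $[-1,k]+1$ and $1-[-1,1]$ are nonnegative and detached at height $0$. Apply Proposition \ref{p.heights} to each. The three integrands are nonnegative, so they can be made small at the same $p$. Using \eqref{e.Hsym}, we obtain a subsequence, a number $\theta\in(0,\frac12)$, and $p=p_n\in[p_0,2p_0]$ such that
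\begin{align}
H_{p,\theta}([0,k])-H_{p,\theta}(0)&\leq\ep,\label{e.U1}\\
H_{p,-1+\theta}([-1,k])-H_{p,-1+\theta}(-1)&\leq\ep,\label{e.U2}\\
H_{p,1-\theta}(1)-H_{p,1-\theta}([-1,1])&\leq\ep.\label{e.U3}
\end{align}

2. (Changing the left boundary) Take $X$ from Lemma \ref{l.glue} with $b'=1$ and $b=k$. Use \eqref{e.Xclose} three times, first with \eqref{e.U1}, then with $\theta\leq1-\theta$, and then with \eqref{e.U3}:
\begin{align*}
\rho_{p,\theta}([0,k],[0,1])&\leq X_{p,\theta}([0,k])\\
&\leq X_{p,\theta}(0)+C\ep+o(1)\\
&\leq X_{p,1-\theta}(1)+C\ep+o(1)\\
&\leq X_{p,1-\theta}([-1,1])+C\ep+o(1)\\
&\leq\rho_{p,1-\theta}([-1,k],[-1,1])+C\ep+o(1).
\end{align*}
The first and last inequalities are Lemma \ref{l.glue}(ii).

3. (Removing the potential) By \eqref{e.dtheta} the left side of the chain is nondecreasing in $\theta$. With \eqref{e.anyp} this gives
\[ \rho_{p,\theta}([0,k],[0,1])\geq\rho_{p,0}([0,k],[0,1])=\gamma(w,1)-\gamma(w,k)+o(1).\]
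On the right side we move the center of the potential to $-1$. For $\theta'\in[-1,1]$, monotonicity, \eqref{e.Hsym} and \eqref{e.U2} give
\begin{equation}\label{e.three}
H_{p,\theta'}([-1,k])\leq H_{p,1+\theta}([-1,k]+2)\leq H_{p,-1+\theta}(-1)+2+\ep\leq3.
\end{equation}
Also $H_{p,\theta'}([-1,1])\geq H_{p,-1}(-1)=-1$. So the derivative in \eqref{e.dtheta} is at most $16p_0$ on this interval. By \eqref{e.anyp},
\begin{align*}
\rho_{p,1-\theta}([-1,k],[-1,1])&\leq\rho_{p,-1}([-1,k],[-1,1])+32p_0\\
&=\gamma(w,2)-\gamma(w,k+1)+32p_0+o(1).
\end{align*}

4. (Conclusion) Steps 2 and 3 show that
\[ \gamma(w,k+1)-\gamma(w,k)\leq\gamma(w,2)-\gamma(w,1)+C(\ep+p_0)+o(1).\]
Send $n\to\infty$, using \eqref{e.slope} and Lemma \ref{l.gamma}(i). We get $\kappa\leq\tau_2-\tau_1+C(\ep+p_0)$, and $\ep,p_0$ were arbitrary.

The last sentence of the theorem follows from \eqref{e.facet} and $\kappa\leq\tau_2\leq2\kappa$.
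\end{proof}

\subsection{The cost of the first step}
\begin{proof}[Proof of Theorem \ref{t.one}]
By Theorem \ref{t.main} it suffices to prove $\kappa\leq\tau_1$. Fix $p_0,\ep\in(0,1)$ as before. Apply the second assertion of Proposition \ref{p.heights} to $[0,k]$ and $-[-1,0]$, and the first assertion to $[-1,k]+1$. Since $H$ is monotone in $\theta$, we obtain a subsequence, $\theta\in(0,\frac12)$ and $p=p_n\in[p_0,2p_0]$ for which \eqref{e.U2} holds and
\[ H_{p,0}([0,k])\leq\ep,\qquad H_{p,0}([-1,0])\geq-\ep.\]
Take $X$ from Lemma \ref{l.glue} with $b'=0$ and $b=k$. By \eqref{e.Xclose},
\begin{align*}
\rho_{p,0}([0,k],0)\leq X_{p,0}([0,k])&\leq X_{p,0}([-1,0])+C\ep+o(1)\\
&\leq\rho_{p,0}([-1,k],[-1,0])+C\ep+o(1).
\end{align*}
By \eqref{e.three} and \eqref{e.dtheta}, the last ratio is at most $\rho_{p,-1}([-1,k],[-1,0])+16p_0$. Now \eqref{e.anyp} gives
\[ \gamma(w,k+1)-\gamma(w,k)\leq\gamma(w,1)+C(\ep+p_0)+o(1),\]
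and we conclude with \eqref{e.slope}.
\end{proof}

\section{The rough phase}\label{s.rough}
It remains to show that a double step is free when the interface is rough. We use Lemma \ref{l.glue} again, this time with a small constant field on the wall. Such a field moves a rough interface by an arbitrarily large distance, and so it almost reverses the order of two interfaces whose boundary heights differ by two.

\begin{proof}[Proof of Theorem \ref{t.rough}]
We will show $\tau_2(e_1)=0$. Then $\kappa(e_1)=0$ by Theorem \ref{t.main}, hence $\kappa\equiv0$, and $\tau_k\equiv0$ by Corollary \ref{c.upper}.

Take $m=e_1$ and $B=B(n,n,n)$, and fix $\ep>0$. In this proof $\la\cdot\ra_{g,\phi}$ and $\rho_\phi$ refer to the constant external field $\phi\in\R$ on the wall.

1. (Cutting and pasting) For $x\in W$ put $v_\phi(x,z)=\la\sigma_{(x,z)}\ra_{0,\phi}$, at $M=\infty$. By vertical translation,
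\begin{equation}\label{e.telescope}
0\leq\la\sigma_{(x,z)}\ra_{-1,\phi}-\la\sigma_{(x,z)}\ra_{1,\phi}=v_\phi(x,z+1)-v_\phi(x,z-1).
\end{equation}
The sum over $z$ is at most $4$. By FKG it follows that $|\partial_\phi\rho_\phi(g,g')|\leq4$ whenever $-1\leq g,g'\leq1$. By \eqref{e.sym},
\[ \frac2NS_B([0,2])=\rho_0(1,[1,-1])-\rho_0([-1,1],-1).\]
Change the field to $\ep$ in the first ratio and to $-\ep$ in the second. Lemma \ref{l.glue}(ii), with $b'=-1$ and $b=1$, gives
\begin{equation}\label{e.rough1}
\frac2NS_B([0,2])\leq8\ep+\frac1N\limsup_{M\to\infty}\big(\la X\ra_{1,\ep}-\la X\ra_{-1,-\ep}\big).
\end{equation}

2. (Counting sites in the wrong order) Take the monotone coupling $\sigma^{j,\phi}$ of the four measures with $j=\pm1$ and $\phi=\pm\ep$. By Lemma \ref{l.glue}(i) we need to count the sites where $\sigma^{1,\ep}=-1$ and $\sigma^{-1,-\ep}=1$. At such a site $\sigma^{1,-\ep}=-1$ and $\sigma^{-1,\ep}=1$ as well. So the two configurations with field $-\ep$ disagree there, and so do the two with field $\ep$.

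For $z<0$ use the first disagreement. By \eqref{e.telescope}, as $M\to\infty$ the expected count in the lower half of the column above $x\in W$ is at most
\[ \frac12\sum_{z<0}\big(v_{-\ep}(x,z+1)-v_{-\ep}(x,z-1)\big)=v^+_\ep(x)-\la s_{(x,1/2)}\ra_{0,-\ep}.\]
Here $v_\ep^+(x)=-\lim_{z\to-\infty}v_{-\ep}(x,z)$ is the magnetization above $x$ in the infinite cylinder with plus boundary condition and wall field $\ep$. For $z>0$ use the second disagreement. By reflection it gives the same bound. The columns above $W'$ contribute $2|W'|$ sites. Hence \eqref{e.rough1} becomes
\begin{equation}\label{e.rough2}
\frac2NS_B([0,2])\leq8\ep+\frac Cn+\frac CN\sum_{x\in W}\big(v^+_\ep(x)-\la s_{(x,1/2)}\ra_{0,-\ep}\big).
\end{equation}

3. (The two averages) If $x$ is far from $\partial B$, then $v_\ep^+(x)$ is at most the magnetization at the center of a large fixed cube with plus boundary condition and field $\ep$ everywhere. Sending $n\to\infty$, then $\ep\to0$, and then the size of the cube to infinity, we get
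\begin{equation}\label{e.rough3}
\limsup_{\ep\to0}\limsup_{n\to\infty}\frac1N\sum_{x\in W}v_\ep^+(x)\leq m^*.
\end{equation}

Now we use the hypothesis. By Bodineau's theorem \cite{Bod06}, every translation invariant Gibbs state at $\beta>\beta_c$ is a convex combination of $\mu^+$ and $\mu^-$. Take the blocks of Section \ref{s.wall} with $K=1$. Since $Y_Q^2$ is even in the spins,
\[ \la Y_Q^2\ra^\pm=\mu^+(Y_Q^2)\geq\mu^+(Y_Q)^2=(m^*)^2.\]
For fixed $\ell$, all but a vanishing fraction of the blocks are far from $\partial B$. The monotone convergence noted at the end of Section \ref{s.reflection} then gives $\liminf_n\Av\la Y_Q^2\ra_{0,0}^{1/2}\geq m^*$. Apply Lemma \ref{l.response} with $p=0$ and $\delta=2\ep$, and send $n\to\infty$ and then $\ell\to\infty$. For every $\ep>0$ we find
\begin{equation}\label{e.rough4}
\liminf_{n\to\infty}\frac1N\sum_{x\in W}\la s_{(x,1/2)}\ra_{0,-\ep}\geq m^*.
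\end{equation}
Insert \eqref{e.rough3} and \eqref{e.rough4} into \eqref{e.rough2}. Sending $n\to\infty$ and then $\ep\to0$ gives $\tau_2(e_1)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{vB} H. van Beijeren, \emph{Interface sharpness in the Ising system}, Comm. Math. Phys. \textbf{40} (1975), 1--6.

\bibitem{Bod99} T. Bodineau, \emph{The Wulff construction in three and more dimensions}, Comm. Math. Phys. \textbf{207} (1999), 197--229.

\bibitem{Bod06} T. Bodineau, \emph{Translation invariant Gibbs states for the Ising model}, Probab. Theory Related Fields \textbf{135} (2006), 153--168.

\bibitem{BEF} J. Bricmont, A. El Mellouki and J. Fr\"ohlich, \emph{Random surfaces in statistical mechanics: roughening, rounding, wetting, \dots}, J. Stat. Phys. \textbf{42} (1986), 743--798.

\bibitem{BFL} J. Bricmont, J.-R. Fontaine and J. L. Lebowitz, \emph{Surface tension, percolation, and roughening}, J. Stat. Phys. \textbf{29} (1982), 193--203.

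\bibitem{CP} R. Cerf and \'A. Pisztora, \emph{On the Wulff crystal in the Ising model}, Ann. Probab. \textbf{28} (2000), no.~3.

\bibitem{CGN} A. Chambolle, M. Goldman and M. Novaga, \emph{Plane-like minimizers and differentiability of the stable norm}, J. Geom. Anal. \textbf{24} (2014), 1447--1489.

\bibitem{Dob} R. L. Dobrushin, \emph{Gibbs state describing coexistence of phases for a three-dimensional Ising model}, Theory Probab. Appl. \textbf{17} (1972), 582--600.

\bibitem{EM} R. S. Ellis and J. L. Monroe, \emph{A simple proof of the GHS and further inequalities}, Comm. Math. Phys. \textbf{41} (1975), 33--38.

\bibitem{Fel} W. M. Feldman, \emph{Limit shapes of local minimizers for the Alt--Caffarelli energy functional in inhomogeneous media}, arXiv:1810.05738.

\bibitem{FV} S. Friedli and Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}, Cambridge University Press, 2017.

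\bibitem{Gri} R. B. Griffiths, \emph{Spontaneous magnetization in idealized ferromagnets}, Phys. Rev. \textbf{152} (1966), 240--246.

\bibitem{IV} D. Ioffe and Y. Velenik, \emph{Low-temperature interfaces: prewetting, layering, faceting and Ferrari--Spohn diffusions}, arXiv:1611.00658.

\bibitem{JL} J. Jiang and S. Lang, \emph{No roughening transition for the Ising model on $\Z^d$ with $d\geq4$}, arXiv:2611.27805.

\bibitem{Leb} J. L. Lebowitz, \emph{Coexistence of phases in Ising ferromagnets}, J. Stat. Phys. \textbf{16} (1977), 463--476.

\bibitem{MM} A. Messager and S. Miracle-Sol\'e, \emph{Correlation functions and boundary conditions in the Ising ferromagnet}, J. Stat. Phys. \textbf{17} (1977), 245--262.

\bibitem{MMR} A. Messager, S. Miracle-Sol\'e and J. Ruiz, \emph{Convexity properties of the surface tension and equilibrium crystals}, J. Stat. Phys. \textbf{67} (1992), 449--470.

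\bibitem{MS95} S. Miracle-Sol\'e, \emph{Surface tension, step free energy, and facets in the equilibrium crystal}, J. Stat. Phys. \textbf{79} (1995), 183--214.

\bibitem{MS13} S. Miracle-Sol\'e, \emph{Wulff shape of equilibrium crystals}, arXiv:1307.5180.

\bibitem{Peled} R. Peled, \emph{High-dimensional Lipschitz functions are typically flat}, Ann. Probab. \textbf{45} (2017), 1351--1447.

\end{thebibliography}
\end{document}
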